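\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
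\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Eigenvarieties around Eisenstein points]{Geometry of eigenvarieties around Eisenstein points and Kostant's theorem in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field and $p$ any prime. We describe the eigenvariety of $\GL_n$ over $F$ around every non-cuspidal classical point of small slope: its overconvergent cohomology is that of a Levi subgroup, shifted in degree. For a general reductive group we classify the irreducible components which have the dimension of the weight space.

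The main tool is a version of Kostant's theorem in $p$-adic families. It needs no density of classical points, and so it applies to groups without discrete series.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The dimension of an eigenvariety at a classical point is expected to reflect the number of degrees in which the point appears in cohomology \cite{Ur}, \cite{Han}. For a group without discrete series, cusp forms appear in several degrees and their families are smaller than the weight space. Classical points need not be dense in these families \cite{CM}, which rules out the usual way of comparing two eigenvarieties.

Eisenstein series can behave differently. Barrera Salazar and Palacios \cite{BP} proved that, for a split prime, the Bianchi eigenvariety is \'etale over the weight space at a large class of ordinary Eisenstein points. Bianchi Eisenstein families are therefore larger than the cuspidal ones, whereas Hilbert Eisenstein families are smaller. They expected similar phenomena for other groups without discrete series.

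In this article we establish the general statement: around an Eisenstein point of small slope, an eigenvariety is governed by the eigenvariety of the Levi subgroup carrying the cuspidal support. We prove
\begin{itemize}
\item a multiplicity-one theorem for $p$-stabilized Eisenstein eigensystems, and
\item local and global results on the geometry of eigenvarieties.
\end{itemize}

\subsection{Multiplicity-one}

Let $F$ be a number field of signature $(r_1,r_2)$, let $p$ be any prime and let $G=\Res_{F/\Q}\GL_n$. Let $x$ be a system of Hecke eigenvalues in the cohomology $H^*(Y_G,\cV_\lambda)$, of Iwahori level at $p$ and arbitrary dominant weight $\lambda$. We assume that $x$ has \emph{small slope} (Definition \ref{d:small}). All ordinary eigensystems do.

Away from $p$, the eigenvalues of $x$ are those of an isobaric sum $\pi_1\boxplus\dots\boxplus\pi_r$, with $\pi_i$ cuspidal on $\GL_{n_i}(\A_F)$. Put
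$$M=\prod_i\Res_{F/\Q}\GL_{n_i},\qquad l(m)=r_1\lceil m/2\rceil+r_2m-1,\qquad l=\sum_i l(n_i).$$
We will see that $x$ determines a $p$-stabilized cuspidal eigensystem $y=(y_1,\dots,y_r)$ for $M$, and an explicit integer $d\geq0$. We say that $x$ is \emph{new} if the tame level is $K_1(\fn)$, where $\fn$ is the product of the prime-to-$p$ conductors of the $\pi_i$. We say that $x$ is \emph{regular} if the $p$-stabilization $y$ has multiplicity one in the Iwahori invariants of the local component at $p$. Ordinary eigensystems are regular, because their parameters at each prime above $p$ have distinct valuations.

\begin{theorem}\label{t:A}
If $x$ is new and regular, then
$$\dim H^{q+i}(Y_G,\cV_\lambda)_x=\binom{l}{i}\quad\text{for all }i\in\Z,\qquad\text{where } q=d+\tfrac12(\dim Y_M-l).$$
\end{theorem}

\subsection{Results about eigenvarieties}

Let $\cW$ be the weight space, of dimension $n[F:\Q]$. Let $\cE_G$ and $\cE_M$ be the eigenvarieties constructed from the full overconvergent cohomology, as in \cite{Han}. We write $\widehat H^i_{G,x}$ and $\widehat H^i_{M,y}$ for the completed stalks of their cohomology sheaves.

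\begin{theorem}\label{t:B}
For every $x$ of small slope and every tame level there are Hecke-equivariant isomorphisms
$$\widehat H^i_{G,x}\cong\widehat H^{i-d}_{M,y}\qquad(i\in\Z)$$
over the completed local ring of $\cW$. They induce a finite injection $\hO_{\cE_G,x}\hookrightarrow\hO_{\cE_M,y}$, which is bijective if no two of the $\pi_i$ share a Satake parameter at a good prime. Every irreducible component of $\cE_M$ through $y$ transfers to $\cE_G$, and every irreducible component of $\cE_G$ through $x$ is such a transfer.
\end{theorem}

\begin{corollary}\label{c:C}
Suppose that $x$ is new and regular.
\begin{enumerate}
\item We have $\dim_x\cE_G=\sum_i\dim_{y_i}\cE_{\GL_{n_i}}$.
\item The weight map is \'etale at $x$ if and only if either $F=\Q$ and all $n_i\leq2$, or $F$ is imaginary quadratic and all $n_i=1$.
\item If all $n_i=1$, then $\cE_G$ is smooth at $x$ of dimension $n(1+r_2+\delta_{F,p})$, where $\delta_{F,p}$ is the Leopoldt defect.
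\item If $F=\Q$ and all $n_i\leq4$, or if $F$ is quadratic and all $n_i\leq2$, then $\cE_G$ is a local complete intersection at $x$ of dimension $\dim\cW-l$.
\end{enumerate}
\end{corollary}

\begin{remark}
\begin{enumerate}
\item For $n=2$ and $F$ imaginary quadratic, part (2) is the \'etaleness theorem of \cite{BP} for the full cohomology. The conditions imposed there on the splitting of $p$, on the conductors and on the weight $(0,0)$ are not needed.
\item Cuspidal families are expected to have dimension $1+r_1\lfloor n/2\rfloor+r_2n$. The families in part (3) exceed this by $n-1-r_1\lfloor n/2\rfloor+n\delta_{F,p}$. For $n=2$ this number is $1$ over an imaginary quadratic field and $-1$ over a real quadratic field, which is the contrast observed in \cite{BP}.
\end{enumerate}
\end{remark}

Now let $G=\Res_{F/\Q}H$, where $H$ is any connected reductive group which is split at the primes above $p$. Theorem \ref{t:B} holds for $G$ under a hypothesis which replaces strong multiplicity one (Theorem \ref{t:main}). The next result is unconditional. We attach to each rational parabolic $P$, with Levi quotient $M$, a finite set of parabolics $Q$ of $G_{\Q_p}$ and eigenvarieties $\cE_{M,Q}$. An explicit condition on roots singles out the \emph{positive} pairs $(P,Q)$. We call an irreducible component \emph{full} if it has the dimension of the weight space, and \emph{cuspidal} if it does not come from a proper Levi subgroup (see \S\ref{ss:full}).

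\begin{theorem}\label{t:D}
The full components of $\cE_G$ are exactly the transfers of the cuspidal full components of $\cE_{M,Q}$, where $(P,Q)$ runs over the positive pairs such that $M(\R)$ has a compact Cartan subgroup modulo the $\Q$-split centre of $M$.
\end{theorem}

For example, the full components for $\GL_n$ over an imaginary quadratic field are all ordinary families of sums of $n$ Hecke characters. For $\GL_n$ over $\Q$ they are sums of Coleman families and characters.

In \cite{BP} the eigensystem appears in a single degree, and \'etaleness follows from Nakayama's lemma as in \cite{BDJ}. In general it appears in $l+1$ degrees, and the classical cohomology does not determine the family. We therefore construct a morphism between the complexes for $M$ and for the boundary of $Y_G$, using the de Rham complex of a Schubert cell. Nakayama's lemma is then applied to this morphism (Theorem \ref{t:kostant}). For $\GL_n$ a second point is that the poles of Eisenstein series do not affect the small slope part (Proposition \ref{p:gln}). This is why all dominant weights are allowed.

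Our classical input is the theory of Eisenstein cohomology of Harder, Schwermer and Franke \cite{Har}, \cite{Sch}, \cite{Fr}, \cite{FS}. Contributions of Levi subgroups to traces and characteristic power series were computed by Urban \cite{Ur} and Gulotta \cite{Gu}; see also \cite{Xi}. Such alternating sums cannot detect components of positive codimension. Non-cuspidal eigenvarieties for some Shimura varieties are studied in \cite{BR}, and Eisenstein eigensystems from maximal parabolics in \cite{Cl2}. The use of the Bruhat filtration on the boundary comes from the ordinary theory \cite{ACC}; McDonald \cite{McD} studies the finite slope boundary cohomology for the Siegel parabolic of a unitary group. The interpolation argument in Theorem \ref{t:D} is that of Chenevier \cite{Ch}; see also \cite{JN}.

We prove nothing about points of critical slope, or about the question of \cite{CM} of which cuspidal families have dense classical points.

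\section{Cohomology of locally symmetric spaces}

\subsection{Notations}\label{ss:not}

Fix an isomorphism $\C\cong\overline{\Q}_p$ and a finite extension $E/\Q_p$, enlarged when needed. Let $G=\Res_{F/\Q}H$, with $H$ connected reductive and split at each $\fp\mid p$. Choose split models of $H$ at these primes and opposite Borel subgroups $B=TN$ and $\overline B$ of $G_{\Z_p}$. Let $I$ be the Iwahori subgroup attached to $B$, and put $N_0=N(\Z_p)$. Roots, the half-sum $\rho$ of the positive roots and the Weyl group $W$ are taken over $E$.

Fix uniformizers $\varpi_\fp$, and let $\Lambda\subset T(\Q_p)$ be generated by the values at $\varpi_\fp$ of the cocharacters of the split tori. Thus $T(\Q_p)=T(\Z_p)\times\Lambda$. Let $\Lambda^+$ be the set of $t\in\Lambda$ with $v_p(\alpha(t))\geq0$ for all $\alpha>0$. We call $t$ \emph{strict} if all these inequalities are strict. Put $\Sigma=I\Lambda^+I$. A character of $\Lambda$ extends to this monoid, trivially on $I$.

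Let $A_G$ be the identity component of the real points of the $\Q$-split centre of $G$. Let $K_\infty$ be the product of $A_G$ and an open subgroup of a maximal compact subgroup of $G(\R)$. For $\GL_n$ we take the whole maximal compact subgroup. Put $X=G(\R)/K_\infty$ and $l(G)=\operatorname{rank}G-\operatorname{rank}K_\infty$. For $\Res_{F/\Q}\GL_m$ this is $l(m)$.

Let $K=K^pI$ be an open compact subgroup of $G(\A_f)$, hyperspecial outside a finite set $S\ni p$. Let $\cH_G$ be the spherical Hecke algebra over $E$ outside $S$. For a rational parabolic $P$ and an $E[\Sigma]$-module $V$ we put
$$C_P(V)=\Hom_{P(\Q)\times K}\big(\mathrm{Sing}_\bullet(X)\otimes\Z[G(\A_f)],V\big),$$
where $K$ acts on $V$ through $I$ and $P(\Q)$ acts trivially on $V$. This complex computes the cohomology of $\partial_P=P(\Q)\backslash X\times G(\A_f)/K$. For $P=G$ we write $Y_G$ for this space. For $P\neq G$ it is homotopy equivalent to the Borel--Serre stratum of type $P$. The algebra $\cH_G$ acts on $C_P(V)$, and so do the operators
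$$(U_tf)(c)=\sum_{n\in N_0/tN_0t^{-1}}nt\cdot f(c\,nt),\qquad t\in\Lambda^+ .$$
They satisfy $U_tU_{t'}=U_{tt'}$. The restriction $C_G(V)\to C_P(V)$ commutes with all these operators. In proofs we may assume that $K$ is neat, by taking invariants under a finite group.

For a dominant weight $\lambda$, let $\cV_\lambda$ be the irreducible representation of $G$ over $E$ of lowest weight $-\lambda$. We let $t\in\Lambda^+$ act on it by $\lambda(t)t$. Then $U_t=\lambda(t)[ItI]$, and we use the same normalization on smooth representations of $G(\Q_p)$.

\begin{definition}\label{d:small}
A character $\delta:\Lambda\to E^\times$ has \emph{small slope} for $\lambda$ if there is a strict $t$ such that
$$v_p(\delta(t))<h(\lambda,t):=\min_{\alpha\text{ simple}}\langle\lambda+\rho,\alpha^\vee\rangle\,v_p(\alpha(t)).$$
An \emph{eigensystem} is a triple $x=(\lambda,\delta,\fm)$, where $\fm$ is the kernel of a character of $\cH_G$. It is \emph{classical} if $H^*(Y_G,\cV_\lambda)_x\neq0$.
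\end{definition}

Here and below, subscripts denote generalized eigenspaces, with $U_t$ having eigenvalue $\delta(t)$.

\subsection{Induced representations}

Let $P$ be a rational parabolic, with unipotent radical $N_P$ and Levi quotient $M$. The double cosets $P(\Q_p)gI$ correspond bijectively to the parabolics $Q\supset T$ of $G_{\Q_p}$ which are conjugate to $P$. We choose the representatives $g=g_Q$ so that $Q=g^{-1}Pg$. Write $Q=LU$ with $L\supset T$, and identify $M_{\Q_p}$ with $L$ by means of $g_Q$. We put
$$U^+=U\cap N,\qquad d_Q=\dim U^+,\qquad \gamma_Q=\text{sum of the roots in }U^+,\qquad\lambda_Q=\lambda+\gamma_Q .$$
We also put $I_Q=I\cap Q$, $I_L=I\cap L$ and $\Sigma_Q=I_Q\Lambda^+I_Q$. The Borel subgroup of $L$ is always $B\cap L$. If $\rho_L$ and $\rho_U$ are the half-sums of the roots in $N\cap L$ and $U$, then
\begin{equation}\label{e:rho}
\lambda_Q+\rho_L=\lambda+\rho+\rho_U .
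\end{equation}
In particular $\lambda_Q$ is dominant for $L$ when $\lambda$ is dominant.

Let $\cH_P$ be the Hecke algebra of $P(\A_f^S)$ with respect to $K^S\cap P$. By the Iwasawa decomposition it acts on $C_P(V)$, extending the action of $\cH_G$. Projection to $M$ gives a surjection $\cH_P\to\cH_M$, and the composite $\cH_G\to\cH_M$ is the unnormalized Satake map.

For a $\Sigma_Q$-module $V$ we define $C_Q(V)$ in the same way as $C_P(V)$, replacing the pair $(G(\Q_p),I)$ by $(P(\Q_p)g_Q,I_Q)$. The sum defining $U_t$ now runs over $(N_0\cap Q)/t(N_0\cap Q)t^{-1}$. For representations of $L(\Q_p)$ we use the normalization
\begin{equation}\label{e:norm}
U_t=\lambda(t)\,|\gamma_Q(t)|_p^{-1}\,[I_LtI_L].
\end{equation}
It differs from $\lambda_Q(t)[I_LtI_L]$ by a $p$-adic unit. Parabolic induction is unnormalized unless we say otherwise.

\begin{lemma}\label{l:bruhat}
For a $\Sigma$-module $V$, the complex $C_P(V)$ has a finite filtration, stable under $\cH_P$ and all $U_t$, whose graded pieces are the $C_Q(V)$. For a smooth representation $\tau$ of $M(\Q_p)$, the space $(\Ind_P^G\tau)^I$ has a $U_t$-stable filtration with one graded piece $\tau^{I_L}$ for each $Q$.
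\end{lemma}

\begin{proof}
The $I$-orbit of a point of $(Q\backslash G)(\Q_p)$ is determined by the Schubert cell containing its reduction. We filter by the subspaces of elements which vanish on the orbits whose cell has dimension less than a given integer.

For $n\in N_0$, the point $Qnt=Qt^{-1}nt$ lies in the cell $Q\backslash QN$. It is an integral point of this cell if and only if $n\in(N_0\cap Q)tN_0t^{-1}$. Otherwise it reduces into the boundary of the cell, which consists of smaller cells. So $U_t$ preserves the filtration, and only the terms with $n\in N_0\cap Q$ survive on the graded pieces. For $\tau$ we finally use that $[U^+(\Z_p):tU^+(\Z_p)t^{-1}]=|\gamma_Q(t)|_p^{-1}$.
\end{proof}

\subsection{Boundary cohomology}

Let $K_{M,\infty}$ be generated by $A_M$ and the image of $K_\infty\cap P(\R)$. For each $g\in P(\A_f^p)\backslash G(\A_f^p)/K^p$, consider the locally symmetric space for $M$ of level $I_L$ at $p$, with tame level the image of $P\cap gK^pg^{-1}$. Let $Y_M$ be the disjoint union of these finitely many spaces, and $C_M(V)$ its cochain complex. The parabolic $Q$ is understood in this notation.

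The space underlying $C_Q$ is fibred over $Y_M$, with fibres homotopy equivalent to nilmanifolds. For a module $V$ inflated from $L$, pull-back gives a map
\begin{equation}\label{e:infl}
C_M(V)\longrightarrow C_Q(V\otimes|\gamma_Q|_p).
\end{equation}
It commutes with $\cH_P$, and with $U_t$ by the index computation above.

By the theorem of Nomizu and van Est, the cohomology of the fibres with coefficients in $\cV_\lambda$ is $H^*(\fu,\cV_\lambda)$, where $\fu=\Lie U$. We apply Kostant's theorem \cite{Ko} to the Borel subgroup $B'=(\overline B\cap L)U$, whose half-sum of roots is $\gamma_Q-\rho$. It gives the following facts.
\begin{itemize}
\item $H^*(\fu,\cV_\lambda)$ is a multiplicity-free sum of irreducible representations $\cV^L_\mu$ of $L$. Each $\mu$ has the form $\lambda_Q-\beta_w$, where $\beta_w=\lambda+\rho-w(\lambda+\rho)$ and $w\in W$.
\item The constituent $\cV^L_{\lambda_Q}$ occurs in degree $d_Q$.
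\item $\Ext^{d_Q}_{B'}(\lambda_Q^{-1},\cV_\lambda)$ is one-dimensional.
\end{itemize}
As representations of $M$, the constituents do not depend on $Q$. By \eqref{e:rho} and the regularity of $\lambda+\rho$, distinct $Q$ give distinct constituents $\cV^L_{\lambda_Q}$. If $\cV_\mu^L$ occurs in degree $\ell(\mu)$, then \cite{Sch}
\begin{equation}\label{e:stratum}
H^i(\partial_P,\cV_\lambda)=\bigoplus_\mu\Big(\Ind_{P(\A_f)}^{G(\A_f)}H^{i-\ell(\mu)}(Y_M^\infty,\cV^L_\mu)\Big)^K,
\end{equation}
where $Y_M^\infty$ indicates the limit over all levels.

\begin{lemma}\label{l:slope}
Let $\delta$ have small slope for $\lambda$.
\begin{enumerate}
\item For the group $L$, the character $\delta$ has small slope for $\lambda_Q$.
\item Let $\cV^L_\mu$ be a constituent with $\mu\neq\lambda_Q$. Then $\delta$ does not occur in $H^*(Y_M,\cV^L_\mu)$ for the operators \eqref{e:norm}. This holds for any tame level and any open subgroup of $K_{M,\infty}$.
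\end{enumerate}
\end{lemma}

\begin{proof}
Let $t$ be as in Definition \ref{d:small}. If $\alpha$ is a simple root of $L$, then $\langle\lambda_Q+\rho_L,\alpha^\vee\rangle=\langle\lambda+\rho,\alpha^\vee\rangle$ by \eqref{e:rho}. Comparing $\alpha$ with a simple root of $G$ in its support gives $\langle\lambda+\rho,\alpha^\vee\rangle v_p(\alpha(t))\geq h(\lambda,t)$. This proves (1).

For (2), the operator $\mu(t)[I_LtI_L]$ preserves a lattice, and $U_t$ is this operator times $\beta_w(t)$, up to a unit. Since $w\neq1$, it dominates a simple reflection $s_\alpha$ in the Bruhat order. Hence $\beta_w\geq\langle\lambda+\rho,\alpha^\vee\rangle\alpha$, and every eigenvalue of $U_t$ has valuation at least $h(\lambda,t)$.
\end{proof}

\section{Eisenstein eigensystems}

\subsection{Isolated eigensystems}

Fix a dominant $\lambda$. Let $\cA$ be the space of $K$-invariant automorphic forms on $G$ with the $A_G$-character and the generalized infinitesimal character of $\cV_\lambda^\vee$. Let $\cA_P$ be the analogous space on $P(\Q)N_P(\A)\backslash G(\A)$. A \emph{cuspidal datum} is a pair $(P,\sigma)$, where $\sigma$ is a cuspidal representation of $M(\A)$, unramified outside $S$, whose induction has these two characters. Put $\fa_M=\Lie(A_M/A_G)$. We use two results.
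\begin{enumerate}
\item[(F1)] The relative Lie algebra cohomologies of $\cA\otimes\cV_\lambda$ and $\cA_P\otimes\cV_\lambda$ are $H^*(Y_G,\cV_\lambda)$ and $H^*(\partial_P,\cV_\lambda)$. Restriction is induced by the constant term. This is \cite[Thm.~18]{Fr}, for $G$ and for $M$, together with \cite{Sch}.
\item[(F2)] The space $\cA$ is a direct sum over the associate classes of cuspidal data. The summand of $(P,\sigma)$ is spanned by the derivatives at $s=0$ of the functions $q(s)E(f,s)$. Here $E(f,s)$, $s\in\fa_{M,\C}^*$, is an Eisenstein series induced from the $\sigma$-isotypic cusp forms, and $q$ is a polynomial clearing its poles \cite[\S1]{FS}.
\end{enumerate}
The relative Weyl group $W(M)$ acts on cuspidal data for $P$, and on characters of $\cH_M$, with the usual shift by the square root of the modulus character.

Let $(P,\sigma)$ be a cuspidal datum. Let $\fm_M\subset\cH_M$ be its Hecke ideal and $\fm\subset\cH_G$ the inverse image. Let $[\sigma]$ be the set of cuspidal representations with the same Hecke ideal and the same infinitesimal character as $\sigma$. Let $\cI$ be the module of germs at $s=0$ of holomorphic, $K$-invariant, $K_\infty$-finite sections of the representations induced from the cusp forms in $[\sigma]$, twisted by $s$. By Hensel's lemma, $\cI$ is the direct sum of submodules $\cI_\delta$, according to the eigenvalues of the $U_t$ at $s=0$.

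\begin{definition}\label{d:isolated}
The eigensystem $x=(\lambda,\delta,\fm)$ is \emph{isolated}, with datum $(P,\sigma)$, if:
\begin{enumerate}
\item[(a)] every cuspidal datum giving $\fm$ is associate to some $(P,\sigma')$ with $\sigma'\in[\sigma]$;
\item[(b)] for $1\neq w\in W(M)$, the ideals $w\fm_M$ and $\fm_M$ differ at infinitely many primes;
\item[(c)] $E(f(s),s)$ is holomorphic at $s=0$ for all $f\in\cI_\delta$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{p:const}
If $x$ is isolated, then restriction followed by projection is an isomorphism
$$H^*(Y_G,\cV_\lambda)_x\xrightarrow{\ \sim\ }H^*(\partial_P,\cV_\lambda)_{\fm_M,\delta}.$$
Every ideal of $\cH_M$ above $\fm$ which occurs in $H^*(\partial_P,\cV_\lambda)$ has the form $w\fm_M$.
\end{proposition}

\begin{proof}
A cuspidal datum for $M$ is also one for $G$. So (a), and (F2) for $M$, give the second assertion. Together with (b) they show that $(\cA_P)_{\fm_M}$ is induced from the cusp forms in $[\sigma]$ times polynomials on $\fa_M$. Let $\cO_0$ be the ring of holomorphic germs at $s=0$, and $\mathrm{Dist}_0$ the $\cO_0$-module of derivatives at $0$. Taking derivatives of sections identifies $\cI_\delta\otimes_{\cO_0}\mathrm{Dist}_0$ with $(\cA_P)_{\fm_M,\delta}$. By (c) we obtain a map
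$$\mathrm{Eis}:(\cA_P)_{\fm_M,\delta}\longrightarrow\cA_x,\qquad f\otimes\partial\longmapsto\partial E(f(s),s).$$
It is surjective by (a) and (F2), since sections in $\cI_{\delta'}$ only produce vectors in the generalized $\delta'$-eigenspace.

The constant term of $E(f(s),s)$ along $P$ is $f(s)+\sum_{w\neq1}M(w,s)f(s)$, where the $M(w,s)$ are the intertwining operators. By (b) there is $\theta\in\cH_M$ which lies in all $w\fm_M$ with $w\neq1$, but not in $\fm_M$. It acts on the $w$-th term by a holomorphic function $\theta_w(s)$ vanishing at $0$. Then $\prod_{w\neq1}(\theta-\theta_w(s))$ kills the sum, so $\theta$ is nilpotent on each of its derivatives at $0$. Therefore the $\fm_M$-part of the constant term is a left inverse of $\mathrm{Eis}$, and hence its inverse. Now apply (F1).
\end{proof}

Fix a large constant $c$, depending only on $G$. We call $\lambda$ \emph{general} if $|\langle w(\lambda+\rho),\alpha^\vee\rangle|>c$ for all $w\in W$, all rational Levi subgroups $M$ and all coroots $\alpha^\vee\in\fa_M$. This excludes finitely many affine hyperplanes. Given $(P,Q)$, let $s_Q(\lambda)\in\fa_M^*$ be the projection of $\lambda+\rho$, formed using $M_{\Q_p}\cong L$. By \eqref{e:rho}, it is the point of evaluation of the Eisenstein series attached to cohomological cusp forms of weight $\lambda_Q$.

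\begin{proposition}\label{p:general}
Let $\lambda$ be general and let $\delta$ have small slope. Then $(\lambda,\delta,\fm)$ is classical if and only if there are a pair $(P,Q)$, with $s_Q(\lambda)$ in the open positive chamber of $P$, and an ideal $\fm_M$ above $\fm$, such that $H^*_{\mathrm{cusp}}(Y_M,\cV^L_{\lambda_Q})_{\fm_M,\delta}\neq0$. The case $P=G$ is allowed.
\end{proposition}

\begin{proof}
The point of evaluation of a cuspidal datum is the projection of some $w(\lambda+\rho)$, so it is far from the walls. Each associate class therefore contains, up to conjugacy, a unique $(P,\sigma)$ for which this point lies in the positive chamber. Its Eisenstein series converge absolutely. In the constant term, the terms with $w\neq1$ are separated from the first by the action of $A_M$. The previous proof then identifies the summand of $(P,\sigma)$ in (F2) with the $\sigma$-part of $\cA_P$. Hence $H^*(Y_G,\cV_\lambda)$ is the direct sum of the corresponding $\sigma$-parts of \eqref{e:stratum}. We conclude by Lemmas \ref{l:bruhat} and \ref{l:slope}.
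\end{proof}

\subsection{\texorpdfstring{$p$}{p}-stabilized eigensystems for \texorpdfstring{$\GL_n$}{GL(n)}}

In this subsection $G=\Res_{F/\Q}\GL_n$.

\begin{proposition}\label{p:gln}
Every classical eigensystem of small slope is isolated.
\end{proposition}

\begin{proof}
By (F1) and (F2), $x$ comes from a cuspidal datum $(P,\sigma)$. Write $\Ind\sigma$ as the normalized induction $\pi_1\times\dots\times\pi_r$, with $\pi_i|\det|^{-s_i}$ unitary. Replacing the datum by an associate one, we assume $s_1\geq\dots\geq s_r$. By Jacquet and Shalika \cite[Thm.~4.4]{JS}, almost all Satake parameters determine the multiset of the $\pi_i$. This gives (a), with $[\sigma]=\{\sigma\}$. The $\pi_i$ are distinct because the infinitesimal character is regular, and (b) follows.

For (c) we may assume that $\delta$ occurs in $(\Ind\sigma_p)^I$. The representation $\sigma$ is regular algebraic, so it contributes to the cohomology of one constituent $\cV^L_\mu$, after replacing $K_{M,\infty}$ by its identity component \cite[Lemme~3.14]{Cl1}. By Lemma \ref{l:slope}, $\delta$ occurs in just one graded piece of $(\Ind\sigma_p)^I$, namely the one with $\lambda_Q=\mu$.

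A cuspidal Eisenstein series is holomorphic wherever its constant terms are. These are sums of products of rank one intertwining operators, each of which exchanges two adjacent factors $\pi_i,\pi_j$ with $i<j$. These operators commute with the $U_t$, so it suffices to show that each is holomorphic on the $\delta$-summand. Since $s_i\geq s_j$, such an operator is holomorphic at $0$ unless $\pi_i\cong\pi_j|\det|$. In that case it has a simple pole along a hyperplane. Its residue takes values in the representation $\Pi$ obtained by replacing $\pi_i\times\pi_j$ by its Langlands quotient, or in a twist of $\Pi$ at the other points of the hyperplane \cite[I.10, I.11 and Appendice]{MW}. It remains to prove that $\delta$ does not occur in $\Pi_p^I$, for then the residue vanishes on the $\delta$-summand near $0$.

The eigenvalues of the $U_t$ on Iwahori invariants are given by the unramified characters in the Jacquet module along $N$. At a prime $\fp\mid p$, a parabolic $Q'$ conjugate to $P$ is a distribution of the positions $1,\dots,n$ among the $r$ blocks. The characters of the graded piece for $Q'$ are obtained by shuffling those of the $\pi_{k,\fp}$ according to this distribution.

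For our $Q$, formula \eqref{e:rho} says that block $k$ occupies the positions of the entries of $\lambda+\rho$ which form the infinitesimal character of $\pi_k$. These entries decrease and $\pi_i\cong\pi_j|\det|$. So the first position occupied by block $i$ or block $j$ belongs to block $i$.

On the other hand, $\pi_{j,\fp}$ is generic with Iwahori invariants, so it is a product of twisted Steinberg representations $\tau_a$. The Langlands quotient of $\pi_{j,\fp}|\det|\times\pi_{j,\fp}$ is a subquotient of the product of the Langlands quotients of $\tau_a|\det|\times\tau_a$. These are ladder representations. By \cite{KL}, each character in the Jacquet module of such a quotient is a shuffle of those of $\tau_a|\det|$ and $\tau_a$ which begins with an entry of $\tau_a$. Hence every character occurring in $\Pi_p^I$ occurs in a graded piece $Q'$ for which the first of these positions belongs to block $j$. Then $Q'\neq Q$, and the character is not $\delta$.
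\end{proof}

Let $x$ be classical of small slope, with $P$, $\sigma$ and $Q$ as in this proof. The objects of the introduction are $y=(\lambda_Q,\delta,\fm_M)$ and $d=d_Q$.

\begin{proof}[Proof of Theorem \ref{t:A}]
We first compute $Y_M$ for $K^p=K_1(\fn)$. The set $\GL_n(F_\fq)/K_1(\fq^m)$ classifies lattices with a surjection onto $\cO_F/\fq^m$. If $P$ is the stabilizer of one subspace, its orbits are classified by the image $\fq^j/\fq^m$ of the part of the lattice in that subspace. The stabilizer of a point in such an orbit projects onto $K_1(\fq^{m-j})\times K_1(\fq^j)$. By induction,
\begin{equation}\label{e:level}
Y_M=\coprod_{\fn_1\cdots\fn_r=\fn}\ \prod_iY_{\GL_{n_i}}(K_1(\fn_i)).
\end{equation}
If $x$ is new, then $\sigma$ contributes only when each $\fn_i$ is the prime-to-$p$ conductor of $\pi_i$, and its tame invariants are then one-dimensional \cite{JPSS}. Now use Propositions \ref{p:const} and \ref{p:gln}, formula \eqref{e:stratum}, the regularity of $x$ and multiplicity one for cusp forms. They give
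$$H^{i}(Y_G,\cV_\lambda)_x\cong H^{i-d}(\Lie M,K_{M,\infty};\sigma_\infty\otimes\cV^L_{\lambda_Q}).$$
The right side is non-zero for some $i$. By \cite[Lemme~3.14]{Cl1} it is then an exterior algebra on $l$ generators, centred at the middle degree of $Y_M$.
\end{proof}

\section{Eigenvarieties}

We return to a general group $G$ as in \S\ref{ss:not}.

\subsection{Overconvergent modules}

The weight space $\cW$ is the rigid space of continuous characters of $T(\Z_p)$. Let $\Omega\subset\cW$ be an open affinoid or a point, with ring $R$ and tautological character $\lambda_R$. We extend $\lambda_R$ to $T(\Q_p)$, trivially on $\Lambda$. Fix a large integer $a$. Let $A$ be the Banach $R$-module of functions $f:N_0\overline B(\Q_p)\to R$ with $f(gb)=\lambda_R(b)^{-1}f(g)$ for $b\in\overline B(\Q_p)$, which are analytic on the residue classes of $N_0$ modulo $p^a$. The monoid $\Sigma$ acts on $A$ by left translation, and $I$ acts by isometries. Let $\cD$ be the continuous $R$-dual of $A$.

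We define $\cD^L$ in the same way for $L$ and the character $\lambda_R\gamma_Q|\gamma_Q|_p$. When $\Omega$ is a dominant weight $\lambda$, we write $\cD_\lambda$ and $\cD^L_{\lambda_Q}$. Matrix coefficients against a lowest weight vector give equivariant surjections $\cD_\lambda\to\cV_\lambda$ and $\cD^L_{\lambda_Q}\to\cV^L_{\lambda_Q}$.

Let $C$ be one of the functors $C_G$, $C_P$, $C_Q$, $C_M$. Torsion-free arithmetic groups have finite classifying spaces. So $C(V)$ is homotopy equivalent, functorially in $V$, to a bounded complex of finite sums of copies of $V$.

\begin{lemma}\label{l:control}
\begin{enumerate}
\item Let $V$ be a Banach space with an action of the relevant monoid, whose compact subgroup acts by isometries. If $\|t^j\|<|\delta(t)|^j$ for some $t\in\Lambda^+$ and some $j$, then $U_t-\delta(t)$ is bijective on $H^*(C(V))$.
\item If $\delta$ has small slope for $\lambda$, then $\cD_\lambda\to\cV_\lambda$ and $\cD^L_{\lambda_Q}\to\cV^L_{\lambda_Q}$ induce isomorphisms on the $\delta$-parts of cohomology.
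\end{enumerate}
\end{lemma}

\begin{proof}
On the bounded complex, $U_t^j=U_{t^j}$ is represented by an operator of norm at most $\|t^j\|$. So $1-\delta(t)^{-j}U_t^j$ is invertible, which proves (1).

For (2), let $t$ be as in Definition \ref{d:small}. There is $j_0$ such that, for all $f\in A$, the translate of $f$ by $t^{j_0}$ is a power series in root coordinates with coefficients bounded by $\|f\|$. The element $t$ multiplies a monomial of weight $\beta$ by $\beta(t)$. Such a monomial lies in $\cV_\lambda^\vee\subset A$ unless $\beta\geq\langle\lambda+\rho,\alpha^\vee\rangle\alpha$ for some simple $\alpha$. So $t^j$ has norm $O(p^{-jh(\lambda,t)})$ on $A/\cV_\lambda^\vee$, and (1) applies to its dual. The same proof works for $L$, by Lemma \ref{l:slope}(1).
\end{proof}

\subsection{Eigenvarieties}\label{ss:eigen}

We use the slope decompositions of \cite[\S\S2--4]{Han}. Fix a strict $t_0$. Suppose that $V$ is the dual of an orthonormalizable Banach $R$-module on which $t_0$ acts compactly. Given $\lambda\in\Omega$ and $h$, we can shrink $\Omega$ so that $C(V)$ has a slope $\leq h$ part for $U_{t_0}$. This is a perfect complex and a direct summand. It is compatible with base change, with exact triangles, and with morphisms commuting with $U_{t_0}$.

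Let $\hO$ be the completed local ring of $\cW$ at $\lambda$. For $h\geq v_p(\delta(t_0))$, let $\hC(V)_\delta$ be the $\delta$-summand of $C(V)^{\leq h}\otimes_R\hO$. Its reduction modulo the maximal ideal computes the $\delta$-part of the cohomology in weight $\lambda$. By Nakayama's lemma, a morphism between such complexes is an isomorphism in the derived category as soon as it is one in weight $\lambda$.

The eigenvariety $\cE_G$ is glued from the spectra of the $R$-algebras generated by $\cH_G$ and the $U_t$ on $H^*(C_G(\cD))^{\leq h}$. It is finite over a Fredholm hypersurface in $\cW\times\mathbb{G}_m$. For $x=(\lambda,\delta,\fm)$ we put
$$\widehat H^i_{G,x}=H^i(\hC_G(\cD)_\delta)_\fm .$$
Then $\hO_{\cE_G,x}$ is the $\hO$-algebra generated by the Hecke operators on $\widehat H^*_{G,x}$. By Lemma \ref{l:control}, an eigensystem of dominant weight and small slope lies on $\cE_G$ if and only if it is classical.

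We define $\cE_{M,Q}$ and $\widehat H^i_{M,y}$ in the same way from $C_M(\cD^L)$ and $\cH_M$. This is the usual eigenvariety of $M$, with its weight map translated by $\gamma_Q$. Indeed, the $U_t$ are invertible in finite slope and $\Lambda^+$ generates $\Lambda$, so the remaining operators of $L$ at $p$ add nothing.

Finally, let $\cX$ be the eigenvariety for the action of $\cH_G$ and the $U_t$ on the direct sum of the complexes $C_M(\cD^L)$, over all $(P,Q)$ up to conjugacy. Then $\cE_G$ is a closed subspace of $\cX$, and there are finite morphisms $\cE_{M,Q}\to\cX$. We call them \emph{transfers}.

\subsection{Kostant's theorem in families}

\begin{theorem}\label{t:kostant}
Let $\lambda$ be dominant and let $\delta$ have small slope. For each $(P,Q)$ there is an isomorphism
$$\hC_M(\cD^L)_\delta[-d_Q]\cong\hC_Q(\cD)_\delta$$
in the derived category of $\hO$-modules, which commutes with $\cH_P$ and all $U_t$.
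\end{theorem}

\begin{proof}
Write $d=d_Q$ and $\gamma=\gamma_Q$, and recall that $B'=(\overline B\cap L)U$.

\emph{Step 1: an extension of $B'$-modules.} Let $Z=B'/(B'\cap\overline B)$. It is an affine space of dimension $d$, on which $U^+$ acts simply transitively. Choose a central cocharacter of $L$ which is positive on $U$. It grades the spaces $\Omega^i(Z)$ of algebraic differential forms, with finite-dimensional pieces. We choose the sign so that the degrees are non-negative. The group $\overline B\cap L$ preserves the degree and $\fu$ lowers it. So the forms of degree at most $m$ give a complex of finite-dimensional $B'$-modules. By Cartan's formula for the Euler vector field, this complex is a resolution of the constants. Put $J_i=(\Omega^i(Z)_{\leq m}\otimes\gamma)^\vee$. We obtain an exact sequence
\begin{equation}\label{e:yoneda}
0\to J_d\to J_{d-1}\to\dots\to J_0\to\gamma^{-1}\to0 .
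\end{equation}
The $U$-invariant volume form $\omega$ on $Z$ has weight $-\gamma$. Dividing by $\omega$ identifies $J_d^\vee$ with the space of functions on $Z$ of degree at most $m-\deg\omega$.

\emph{Step 2: induction.} Let $J$ be a finite-dimensional algebraic representation of $B'$. Consider the functions $f:(N_0\cap L)B'(\Q_p)\to J^\vee\otimes R$ such that
$$f(gb)=\lambda_R(b)^{-1}\,b^{-1}f(g)\qquad(b\in B'(\Q_p)),$$
which are analytic on the residue classes of $N_0\cap L$ modulo $p^a$. Let $\mathbb{D}(J)$ be the dual of this module. Then $\mathbb{D}$ is an exact functor to $\Sigma_Q$-modules of the kind considered in \S\ref{ss:eigen}, and $\mathbb{D}(\gamma^{-1})=\cD^L\otimes|\gamma|_p$.

Let $A^Q$ be the module of restrictions to $Q$ of the functions in $A$, and $\cD^Q$ its dual. We view $A^Q$ as a module of functions on $(N_0\cap L)\times U^+(\Z_p)$. Evaluation at the base point of $Z$ identifies the functions defining $\mathbb{D}(J_d)$ with the elements of $A^Q$ which are polynomial of degree at most $m-\deg\omega$ in the second variable. So we have maps of $\Sigma_Q$-modules
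$$\mathbb{D}(J_d)\twoheadleftarrow\cD^Q\hookrightarrow\cD .$$
The valuation of $\beta(t_0)$ tends to infinity with the degree of a monomial of weight $\beta$. For large $m$, the estimate in the proof of Lemma \ref{l:control}(2) therefore shows that Lemma \ref{l:control}(1) applies to the kernel of the first map in weight $\lambda$. Fix such an $m$. From \eqref{e:infl}, the connecting morphism of $\mathbb{D}$ applied to \eqref{e:yoneda}, and the two maps above, we obtain
\begin{multline*}
\Phi:\ \hC_M(\cD^L)_\delta[-d]\to\hC_Q(\mathbb{D}(\gamma^{-1}))_\delta[-d]\to\hC_Q(\mathbb{D}(J_d))_\delta\\
\xleftarrow{\ \sim\ }\hC_Q(\cD^Q)_\delta\to\hC_Q(\cD)_\delta .
\end{multline*}
Every arrow is Hecke-equivariant. It remains to show that $\Phi$ is an isomorphism in weight $\lambda$.

\emph{Step 3: the algebraic class.} We now work in weight $\lambda$. Let $v\in\cV_\lambda$ be a lowest weight vector. We may take $m$ so large that the functions $u\mapsto\xi(uv)$ on $U^+$, for $\xi\in\cV_\lambda^\vee$, lie in $J_d^\vee$. Then there is a $B'$-map $J_d\otimes\lambda^{-1}\to\cV_\lambda$ which sends evaluation at the base point to $v$. Twisting \eqref{e:yoneda} by $\lambda^{-1}$ and pushing out gives a class
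$$\kappa'\in\Ext^d_{B'}(\lambda_Q^{-1},\cV_\lambda).$$

We claim that $\kappa'\neq0$. Restrict it to $U^+$, and push it out along the projection of $\cV_\lambda$ to its lowest weight space, which is $U^+$-invariant. The dual of the resulting extension is the pull-back along $\omega$ of the de Rham resolution of the constants on $U^+$. The modules $\Omega^i(U^+)$ are injective, and their invariants form the Chevalley--Eilenberg complex of $\Lie U^+$. So this pull-back is, up to sign, the class of $\omega$ in $H^d(\Lie U^+,E)$. This class is non-zero because $\Lie U^+$ is nilpotent of dimension $d$.

By Kostant's theorem, the space
$$\Ext^d_Q(\cV^L_{\lambda_Q},\cV_\lambda)=\Hom_L(\cV^L_{\lambda_Q},H^d(\fu,\cV_\lambda))$$
is a line. Restriction to $B'$ and to the lowest weight vector maps it to the line containing $\kappa'$. This map is injective, as one sees by restricting further to $U$. Hence $\kappa'$ is the restriction of a class $\kappa\in\Ext^d_Q(\cV^L_{\lambda_Q},\cV_\lambda)$, and $\kappa$ induces the inclusion of the constituent $\cV^L_{\lambda_Q}$ in $H^d(\fu,\cV_\lambda)$.

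\emph{Step 4: comparison.} Put $\ind J=\mathbb{D}(J\otimes\lambda)$, viewed as an $I_Q$-module. If $J$ is a representation of $Q$, matrix coefficients give a natural map $\epsilon:\ind J\to J$. The composite $\cD^Q\to\cD_\lambda\to\cV_\lambda$ equals $\cD^Q\to\mathbb{D}(J_d)\to\ind\cV_\lambda\to\cV_\lambda$. The composite $\ind\lambda_Q^{-1}\to\ind\cV^L_{\lambda_Q}\to\cV^L_{\lambda_Q}$ is the specialization map $\mathrm{sp}$. Since $\ind$ is exact and $\epsilon$ is natural,
$$\epsilon\circ\ind(\kappa')=\kappa\circ\mathrm{sp}\qquad\text{in }\Ext^d_{I_Q}(\cD^L_{\lambda_Q},\cV_\lambda).$$
By Lemma \ref{l:control}(2), the reduction of $\Phi$ is thus identified with pull-back followed by cup product with $\kappa$,
$$H^{i}(Y_M,\cV^L_{\lambda_Q})_\delta\longrightarrow H^{i+d}(C_Q(\cV_\lambda))_\delta .$$
Consider the Leray spectral sequence $H^i(Y_M,H^j(\fu,\cV_\lambda))\Rightarrow H^{i+j}(C_Q(\cV_\lambda))$. The operator $U_t$ acts on its second page by \eqref{e:norm}. By Lemma \ref{l:slope}(2), the $\delta$-part of this page is the single row $H^i(Y_M,\cV^L_{\lambda_Q})_\delta$, with $j=d$. By Step 3, cup product with $\kappa$ induces an isomorphism onto this row. So it is an isomorphism.
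\end{proof}

\subsection{Local results}

\begin{theorem}\label{t:main}
Let $x=(\lambda,\delta,\fm)$ be a classical eigensystem of small slope which is isolated, with datum $(P,\sigma)$. There is a unique $Q$ such that $y=(\lambda_Q,\delta,\fm_M)$ lies on $\cE_{M,Q}$, and the following hold.
\begin{enumerate}
\item There are isomorphisms $\widehat H^i_{G,x}\cong\widehat H^{i-d_Q}_{M,y}$ of $\hO$-modules, commuting with $\cH_G$ and all $U_t$.
\item They induce a finite injection $\hO_{\cE_G,x}\hookrightarrow\hO_{\cE_{M,Q},y}$. It is bijective if the Satake map is unramified at $\fm_M$ at every prime outside $S$.
\item Every irreducible component of $\cE_{M,Q}$ through $y$ transfers into $\cE_G$. Every irreducible component of $\cE_G$ through $x$ is such a transfer.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $C=\hC_P(\cD)_\delta$. By Lemma \ref{l:bruhat} and Theorem \ref{t:kostant}, $C$ is a successive extension of the complexes $\hC_M(\cD^L)_\delta[-d_Q]$. On these, $\cH_P$ acts through $\cH_M$, with finitely many maximal ideals in the support. Let $\mathcal N$ be the set of those which agree with $\fm_M$ at almost all primes.

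The algebra $\cH_P$ is not commutative, so we construct the projection to $\mathcal N$ by hand. Given any finite set of primes, we can choose $\theta\in\cH_P$ supported away from it, whose image is a unit at the ideals in $\mathcal N$ and vanishes at the other ideals of the support. Let $e_\theta$ be the idempotent endomorphism of $C$, polynomial in $\theta$, which cuts out the part where $\theta$ is invertible. If $\theta$ and $\theta'$ have disjoint supports, then they commute. The idempotent $e_\theta(1-e_{\theta'})$ kills the cohomology of each graded piece, so it is zero. By symmetry $e_\theta=e_{\theta'}$. Any two choices can be compared with a third one, so $e=e_\theta$ does not depend on $\theta$. In particular $e$ commutes with all of $\cH_P$. The same construction applies to each step of the filtration.

Restriction now gives an equivariant morphism
$$(\hC_G(\cD)_\delta)_\fm\longrightarrow(eC)_\fm .$$
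By Lemma \ref{l:control}, the second assertion of Proposition \ref{p:const} and condition (b), the only ideal in $\mathcal N$ which can lie above $\fm$ is $\fm_M$. So in weight $\lambda$ this morphism is the isomorphism of Proposition \ref{p:const}. By Nakayama's lemma it is an isomorphism.

The cohomology of $(eC)_\fm$ is computed by long exact sequences from the modules $H^{*-d_Q}(\hC_M(\cD^L)_\delta)_{\fm_M}$. Such a module is non-zero only if $\fm_M$ occurs in $H^*(Y_M,\cV^L_{\lambda_Q})$. By (a) and (b), this forces $\sigma$ to have the infinitesimal character of $(\cV^L_{\lambda_Q})^\vee$, which holds for at most one $Q$. Some $Q$ does contribute, since $x$ is classical. This proves the first assertion and (1).

Both rings in (2) are finite $\hO$-algebras acting faithfully on the same module, and the first is contained in the second. If the Satake map is unramified, the maximal ideal of the first generates that of the second, and they are equal by Nakayama's lemma.

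By (2), the ideal of $\cE_G$ in $\cX$ pulls back to zero near $y$. Hence the components through $y$ map into $\cE_G$. A finite injection is surjective on spectra, so their images cover the germ of $\cE_G$ at $x$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
Combine Theorem \ref{t:main} with Proposition \ref{p:gln}. For $\GL_n$ the Satake map sends $r$ monic polynomials to their product, and it is unramified where they are pairwise coprime.
\end{proof}

\subsection{Components of full dimension}\label{ss:full}

A component of $\cE_G$ is \emph{cuspidal} if it is not contained in the transfer of any $\cE_{M,Q}$ with $P\neq G$. The same definition applies with $M$ in place of $G$. A pair $(P,Q)$ is \emph{positive} if $s_Q(\lambda)$ lies in the open positive chamber of $P$ for some dominant $\lambda$. This includes $P=G$. The condition on $M(\R)$ in Theorem \ref{t:D} says that $l(M)=0$.

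We use two known facts.
\begin{enumerate}
\item[(D)] Let $\cZ$ be a full component. Fix a non-empty open cone of dominant weights and finitely many affine hyperplanes. Then the points of $\cZ$ of small slope, with algebraic weight in the cone and outside the hyperplanes, are Zariski dense. Indeed, $\cZ$ is finite over a component of a Fredholm hypersurface, so its image in $\cW$ is Zariski open and contains an algebraic weight. The slope is bounded near a point above this weight, and the required weights accumulate there; see \cite[\S6.4]{Ch}.
\item[(V)] If $l(M)>0$, the weights of the cuspidal cohomology of $M$ lie in a proper linear subspace. Indeed, the coefficient system must be isomorphic to its conjugate dual modulo $A_M$ \cite[II.6.12]{BW}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{t:D}]
Let $\cZ$ be a full component of $\cE_G$. Consider its points of small slope and general weight $\lambda$, such that $\lambda_Q$ avoids the subspace of (V) whenever $l(M)>0$. They are Zariski dense by (D). By Proposition \ref{p:general}, a dense subset of them consists of transfers of cuspidal classical points $y$ of a single $\cE_{M,Q}$. The pair $(P,Q)$ is then positive, and $l(M)=0$. As the transfer is finite, there is a full component $\cZ'$ of $\cE_{M,Q}$ which contains such a point $y$ and maps onto $\cZ$.

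Suppose that $\cZ'$ is not cuspidal. Then $y$ is the transfer of a point for a proper Levi subgroup $M'$ of $M$. This point has small slope by Lemma \ref{l:slope}(1), so it is classical. The real part of the Satake parameter of $y$ at a good prime therefore has the same projection to $\Lie(A_{M'}/A_M)^*$ as some $w(\lambda+\rho)$. This projection is large, since $\lambda$ is general. But $y$ is cuspidal, hence unitary up to a twist. So this real part lies, modulo the centre, in the convex hull of the Weyl orbit of $\rho_L$. This is a contradiction when the constant $c$ is large.

Conversely, let $(P,Q)$ be positive and let $\cZ'$ be a cuspidal full component of $\cE_{M,Q}$. Consider the points $y\in\cZ'$ such that $\lambda$ is dominant and general, $s_Q(\lambda)$ is positive, $\delta$ has small slope for $\lambda$, and $y$ is not a transfer from a proper Levi subgroup of $M$. The last condition removes a proper closed subspace, so these points are Zariski dense by (D). They are classical. Proposition \ref{p:general} for $M$ shows that they occur in cuspidal cohomology. Proposition \ref{p:general} for $G$ then shows that their transfers lie on $\cE_G$. Since $\cE_G$ is closed in $\cX$, it contains the transfer of $\cZ'$. This transfer is closed and irreducible of dimension $\dim\cW$, so it is a full component.
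\end{proof}

\begin{corollary}\label{c:torsion}
Let $G=\Res_{F/\Q}\GL_m$ with $l(m)>0$. Then no full component of $\cE_G$ passes through a cuspidal classical point of small slope.
\end{corollary}

\begin{proof}
By Theorem \ref{t:D}, such a point would be the transfer of a point for a proper Levi subgroup. That point has small slope, so it is classical. This contradicts \cite[Thm.~4.4]{JS}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:C}]
Only one term of \eqref{e:level} contributes to $\widehat H^*_{M,y}$. On that term, the space, the function module and the operators at $p$ are all products over $i$. By Theorem \ref{t:B} and the K\"unneth formula,
$$\widehat H^{*+d}_{G,x}\cong\widehat H^*_{y_1}\,\widehat\otimes_E\cdots\widehat\otimes_E\,\widehat H^*_{y_r}.$$
Here $\widehat H^*_{y_i}$ is the completed stalk for $\GL_{n_i}$, a module over the completed local ring $\hO_i$ of its weight space. The dimension of an eigenvariety at a point is the dimension of the support of this stalk. This proves (1).

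We now describe $\widehat H^*_{y_i}$ in three cases. In each one it is a non-zero free module over a quotient of $\hO_i$, and the Hecke operators act by scalars.
\begin{itemize}
\item Suppose $l(n_i)=0$. By Theorem \ref{t:A} for $y_i$, the minimal complex is $\hO_i$ in a single degree.
\item Suppose $l(n_i)=1$. The minimal complex is $\hO_i\xrightarrow{f}\hO_i$, and $f\neq0$ by Corollary \ref{c:torsion}. So the cohomology is $\hO_i/(f)$, in a single degree.
\item Suppose $n_i=1$. Up to finite stabilizers, the space is a finite union of tori whose fundamental group has finite index in $\cO_F^\times$. The complex is a summand of a sum of Koszul complexes on the elements $\lambda_R(\varepsilon)-1$, where $\varepsilon$ runs over a basis of this group. In logarithmic coordinates these elements are units times linear forms, which span a space of dimension $r_1+r_2-1-\delta_{F,p}$. So the cohomology is free over a regular quotient of $\hO_i$ of dimension $1+r_2+\delta_{F,p}$. By the finiteness of ray class groups, a power of each Hecke operator is an invertible scalar. By Hensel's lemma, so is the operator itself.
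\end{itemize}
If all blocks fall under these cases, then $\hO_{\cE_G,x}$ is the completed tensor product of the corresponding quotients. This proves (3). It also proves (4), since $l(n_i)\leq1$ for the blocks listed there. If $l=0$, it gives $\hO_{\cE_G,x}=\hO$, so the weight map is \'etale. If $l>0$, then $\dim_x\cE_G<\dim\cW$ by (1) and Corollary \ref{c:torsion}. Since $l=0$ exactly in the two cases listed in (2), the proof is complete.
\end{proof}

\end{document}
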